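\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\LL}{\mathcal L}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Phase-plane conditions for stability and the symmetric Gaussian isoperimetric problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Among centrally symmetric sets of prescribed Gaussian measure, those of least Gaussian perimeter are expected to be round cylinders or their complements. This question goes back to Barthe. We settle it in the plane: every minimiser is a disc, a strip, or the complement of one, and there is a single transition between the two shapes. The same shapes are the only stable equilibria. The obstacle is a family of non-circular convex ovals that satisfy the Euler--Lagrange equation. We prove that they are all unstable by following the curvature in its phase plane and showing that a flight time decreases with the energy whenever it is at least $\pi/2$. The argument also solves the isoperimetric problem in convex Gaussian sectors of opening at least $\pi/2$, and shows that non-circular minimisers occur in every narrower sector.
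\end{abstract}

\section{Introduction}

A basic problem in the calculus of variations is to enclose a given mass with as little boundary as possible. For the standard Gaussian measure on $\R^d$, the optimal sets are half-spaces \cite{Bo,ST}. A half-space is not invariant under $x\mapsto-x$, and it is natural to ask what replaces it when this symmetry is imposed. The question was raised by Barthe \cite{Ba}. It arose again in communication complexity \cite{CR} and appears in O'Donnell's list of open problems \cite{OD}. The expected answer \cite{He1,He2} is that a minimiser, or its complement, is a round cylinder $B^k\times\R^{d-k}$, where $B^k$ is a centred ball and $1\le k\le d$.

Several partial results are known. Barchiesi and Julin \cite{BJ} proved that the symmetric strip is optimal when the measure is sufficiently close to one. The boundary of a minimiser satisfies $H=\langle x,N\rangle+\lambda$ for a constant $\lambda$, where $H$ is the mean curvature and $N$ the outer normal. Heilman \cite{He2} showed that if a set remains minimising after multiplication by a line, then it or its complement is convex, and that it is a round cylinder except possibly when $H\ge0$ and $\lambda<0$. The analogous problem for antipodally symmetric subsets of spheres was treated by Viana \cite{Vi}. A bound obtained by letting the dimension of the sphere tend to infinity does not depend on $d$. It therefore cannot be sharp in the plane at measure $1/2$, where a three-dimensional ball does better than a disc. As far as we know, the problem has remained open for every $d\ge2$.

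The difficulty is already present in the plane. Chang \cite{Ch} proved that for each $\lambda\in(-2/\sqrt3,0)$ there is a centrally symmetric convex curve which solves the equation and is not a circle. These ovals lie in the case left open in \cite{He2}. They have no closed form, and near the circle from which they bifurcate the eigenvalue that decides their stability is arbitrarily small. Similar curves appear in the isoperimetric problem for a sector of the Gaussian plane. Adams, Corwin, Davis, Lee and Visocchi \cite{AC} proved that a ray is sometimes optimal there, and conjectured from numerical experiments that a ``rounded polygon'' is sometimes optimal.

Our aim is to decide the stability of these curves without computing them. We use the approach of Lessinnes and Goriely \cite{LG} to autonomous one-dimensional functionals. The derivative of a stationary solution solves the linearised equation, so the sign of the second variation can be read from the number of times the phase-plane trajectory meets a distinguished line. In a borderline case it is given instead by the derivative of a flight time with respect to the energy. Here the independent variable is the angle of the normal, and the equation is autonomous because the Gaussian measure is invariant under rotations. Counting crossings eliminates every non-circular closed curve except the ovals, which are exactly the borderline case. The new step is to find the sign of the derivative of the flight time for all of them at once.

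We first state the two problems and summarise the results. We then reduce the second variation to a Sturm--Liouville problem with Neumann conditions and count its negative eigenvalues. Finally, we apply the count to symmetric sets and to sectors. Existence and regularity are treated in the appendix.

\section{Problem statement, definitions and summary of main results}\label{sec-state}

Let $g(x)=e^{-|x|^2/2}/(2\pi)$ on $\R^2$. For a measurable subset $\Omega$ of an open set $U\subset\R^2$, the measure and the relative perimeter are
\[
\gamma(\Omega)=\int_\Omega g\,\dd x,\qquad P(\Omega)=\int_{U\cap\partial^*\Omega}g\,\dd\mathcal H^1 .
\]
Here $\partial^*\Omega$ is the reduced boundary, and $P(\Omega)=\infty$ if $\Omega$ does not have locally finite perimeter in $U$. Sets that differ by a null set are identified. We consider two problems.
\begin{itemize}
\item The \textit{symmetric problem}: $U=\R^2$, and $P$ is minimised among sets with $\Omega=-\Omega$ and $\gamma(\Omega)=q$.
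\item The \textit{sector problem}: $U$ is the sector with vertex at the origin and polar angles in $(0,\alpha)$, where $0<\alpha<\pi$, and $P$ is minimised among sets with $\gamma(\Omega)=q\,\gamma(U)=q\alpha/(2\pi)$.
\end{itemize}
Taking complements in $U$ does not change $P$, so we assume throughout that $0<q\le1/2$.

On a smooth boundary curve, let $s$ be the arc length, $T$ the unit tangent and $N$ the outer normal. The curvature $\kappa$ is defined by $N_s=\kappa T$, and we write $p=\langle x,N\rangle$.

\begin{definition}
An \textit{equilibrium} is an admissible set whose relative boundary $\Sigma$ is a non-empty, smooth, properly embedded curve, not necessarily connected, on which
\begin{equation}\label{EL}
\kappa=p+\lambda
\end{equation}
for a constant $\lambda$. In the sector problem, $\Sigma$ must also avoid the vertex and be orthogonal to the sides at its end points. An equilibrium is \textit{stable} if
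\begin{equation}\label{Q}
Q[u]=\int_\Sigma\big(u_s^2-(1+\kappa^2)u^2\big)\,g\,\dd s\ \ge0
\end{equation}
for every \textit{admissible perturbation} $u$ with $\int_\Sigma u\,g\,\dd s=0$. An admissible perturbation is a smooth, compactly supported function on $\Sigma$, which in the symmetric problem must also satisfy $u(-x)=u(x)$.
\end{definition}

On a curved component of $\Sigma$, the curvature, as a function of the angle $\theta$ of the normal, will be shown to satisfy
\begin{equation}\label{ode}
\kappa''+V'(\kappa)=0,\qquad V(\kappa)=\frac{\kappa^2}2-\lambda\kappa-\ln\kappa,\qquad\kappa>0 .
\end{equation}
Primes denote derivatives with respect to $\theta$, except on $V$ and on the functions of $a$ in (\ref{hG}) below. Equation (\ref{ode}) describes a particle in the potential $V$, with conserved energy $E=\kappa'^2/2+V(\kappa)$. The potential is strictly convex and tends to infinity at both ends of $(0,\infty)$. Hence every non-constant solution is periodic and is even about each zero of $\kappa'$. The \textit{flight time} $\tau=\tau(E,\lambda)$ is the distance in $\theta$ between consecutive zeros of $\kappa'$. It is half the least period and is a smooth function of $(E,\lambda)$. For a non-constant solution on $[0,b]$, we count the points where the trajectory $(\kappa,\kappa')$ meets the horizontal axis, as in \cite{LG}:
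\[
I=\#\{\theta\in[0,b]:\ \kappa'(\theta)=0\}.
\]

The relevant solutions have $\kappa'(0)=\kappa'(b)=0$, so that $I\ge2$. We will show that they give unstable equilibria when $I\ge3$, and also when $I=2$ and $\partial\tau/\partial E<0$ (Theorem~\ref{th-index}). The central estimate is the implication
\[
\tau\ge\frac\pi2\quad\Longrightarrow\quad\frac{\partial\tau}{\partial E}<0,
\]
valid for every $\lambda$ (Theorem~\ref{th-time}). It leads to the classification in Table~\ref{tab}.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|}
\hline
\multicolumn{2}{|c|}{Symmetric problem}\\
\hline\hline
two parallel lines & stable\\
centred circle of radius $r$ & stable if and only if $r^2\le3$\\
oval ($I=2$ on a quarter turn) & unstable\\
any other equilibrium & unstable\\
\hline\hline
\multicolumn{2}{|c|}{Sector problem}\\
\hline\hline
centred circular arc of radius $r$ & stable if and only if $1+r^2\le\pi^2/\alpha^2$\\
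ray orthogonal to a side & exists if and only if $\alpha\ge\pi/2$\\
any other equilibrium, $\alpha\ge\pi/2$ & unstable\\
\hline
\end{tabular}
\caption{The equilibria of the two problems, described by their boundaries.}\label{tab}
\end{table}

To describe the minimisers, we use the following functions of $a\ge0$:
\begin{equation}\label{hG}
\phi(a)=\frac{e^{-a^2/2}}{\sqrt{2\pi}},\quad\Psi(a)=\int_a^\infty\!\phi,\quad h=\frac\phi\Psi,\quad G=h^2+2\ln(2\Psi).
\end{equation}
Our main result (Theorem~\ref{th-sym}) is the sharp inequality
\[
P(\Omega)\ \ge\ \min\Big\{\,2\phi\big(\Psi^{-1}(q/2)\big),\ \ q\sqrt{2\ln(1/q)}\,\Big\}
\]
for every symmetric $\Omega\subset\R^2$ of measure $q\le1/2$, together with all cases of equality. The corresponding result for sectors is Theorem~\ref{th-sec}.

\section{The second variation}

We start from the following fact, proved in Appendix~\ref{app}.

\begin{proposition}\label{pr-reg}
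Both problems have minimisers, and every minimiser is a stable equilibrium.
\end{proposition}

Since there is only one linear constraint, an equilibrium is unstable as soon as $Q$ is negative definite on a two-dimensional space of admissible perturbations. We will always prove instability of non-circular curves in this way.

\begin{proposition}\label{pr-curve}
Each component $\Gamma$ of the boundary of an equilibrium is either straight or compact with nowhere vanishing curvature. In the second case, orient $\Gamma$ so that $\kappa>0$ and write $N=(\cos\theta,\sin\theta)$, $T=(-\sin\theta,\cos\theta)$. Then $\kappa$ solves (\ref{ode}), and for a constant $C>0$,
\begin{equation}\label{geom}
\kappa=Ce^{|x|^2/2},\qquad x=pN+\kappa'T,\qquad x'=T/\kappa .
\end{equation}
For perturbations supported on $\Gamma$,
\begin{equation}\label{Qtheta}
Q[u]=\frac C{2\pi}\int\big(u'^2-V''(\kappa)u^2\big)\,\dd\theta,\qquad V''(\kappa)=1+\frac1{\kappa^2}.
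\end{equation}
\end{proposition}

\begin{proof}
By (\ref{EL}), $\kappa_s=p_s=\kappa\langle x,T\rangle=\kappa\,(|x|^2/2)_s$. Hence $\kappa e^{-|x|^2/2}$ is a constant $C$ on $\Gamma$. If $C=0$, then $\Gamma$ is straight. Otherwise, reversing the orientation changes the signs of $\kappa$, $p$ and $\lambda$ and leaves $Q$ unchanged, so we may assume $C>0$. The inequality $Ce^{|x|^2/2}\le|x|+|\lambda|$ shows that $\Gamma$ is bounded, hence compact.

We have $\dd\theta=\kappa\,\dd s$, so $x'=T/\kappa$ and $p'=\langle x,T\rangle$. Differentiating again gives $p''+p=1/\kappa$. With $p=\kappa-\lambda$, this yields (\ref{ode}) and (\ref{geom}). Finally, $g\,\dd s=C\,\dd\theta/(2\pi\kappa^2)$ and $u_s=\kappa u'$, which gives (\ref{Qtheta}).
\end{proof}

By (\ref{geom}), a curved component with constant curvature lies on a circle centred at the origin.

\begin{proposition}\label{pr-conn}
For a stable equilibrium, $\Sigma$ is connected in the sector problem, and $\Sigma=\Gamma\cup(-\Gamma)$ for a single component $\Gamma$ in the symmetric problem.
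\end{proposition}

\begin{proof}
Let $\Sigma_1$ be a component in the first case, and a union $\Gamma\cup(-\Gamma)$ in the second. Let $\chi$ be a smooth, compactly supported function equal to one near zero. Set $u=\chi(|x|/R)$ on $\Sigma_1$ and $u=0$ on the rest of $\Sigma$. The components are compact or straight, so $Q[u]\to-\int_{\Sigma_1}(1+\kappa^2)g\,\dd s<0$ as $R\to\infty$. Two different choices of $\Sigma_1$ would give two such perturbations with disjoint supports, and $Q$ would be negative definite on their span.
\end{proof}

The form (\ref{Qtheta}) is associated with $-\LL$, where
\[
\LL=\frac{\dd^2}{\dd\theta^2}+1+\frac1{\kappa^2}.
\]
Differentiation of (\ref{ode}) gives $\LL\kappa'=0$. Since the potential in $\LL$ exceeds one, Sturm comparison with $\sin\theta$ shows that
\begin{equation}\label{taupi}
\tau<\pi .
\end{equation}

\begin{proposition}\label{pr-closed}
A closed component of the boundary of an equilibrium is convex and surrounds the origin. If it is not a circle, then $\tau=\pi/n$ for an integer $n\ge2$.
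\end{proposition}

\begin{proof}
The component is embedded and its curvature does not vanish. It is therefore convex, and is parametrised by $\theta\in\R/2\pi\mathbb Z$. A circle is centred at the origin. Otherwise $2\pi=2n\tau$ for an integer $n$, and $n\ge2$ by (\ref{taupi}). By (\ref{geom}), the curve is invariant under the rotation by $2\pi/n$ about the origin. The origin is then the centroid of the convex region that the curve bounds.
\end{proof}

\section{Neumann boundary conditions}

In this section $\kappa$ is a non-constant solution of (\ref{ode}) on $[0,b]$ with $\kappa'(0)=\kappa'(b)=0$, so that $b=(I-1)\tau$. We denote by $n_-$ the number of negative eigenvalues of $-\LL$ on $[0,b]$ with the conditions $u'(0)=u'(b)=0$. The Neumann criterion of \cite{LG} detects one negative eigenvalue. Because the measure is constrained, we need to detect two.

Let $w$ solve
\begin{equation}\label{w}
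\LL w=0,\qquad w(0)=1,\quad w'(0)=0 .
\end{equation}
We use Sturm's oscillation theorem \cite[Chapter~8]{CL} in the following form. If $w(b)\ne0$ and $w$ has $z$ zeros in $(0,b)$, then
\begin{equation}\label{sturm}
n_-=\begin{cases}z+1&\text{if }w(b)w'(b)<0,\\ z&\text{if }w(b)w'(b)\ge0.\end{cases}
\end{equation}
The next statement is the counterpart, for two eigenvalues, of Theorems~1 and~2 of \cite{LG}. The link between the Morse index and the flight time is classical; see also \cite{Sc}.

\begin{theorem}\label{th-index}
If $I\ge3$, then $n_-\ge2$. If $I=2$, then $n_-=2$ when $\partial\tau/\partial E<0$, and $n_-=1$ otherwise.
\end{theorem}

\begin{proof}
The solutions $w$ and $\kappa'$ of $\LL u=0$ are linearly independent, since $\kappa'(0)=0$. By the Sturm separation theorem they have no common zero, and $w$ vanishes exactly once between consecutive zeros of $\kappa'$. Thus $w(b)\ne0$ and $z=I-1$. The first assertion follows from (\ref{sturm}).

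Let $I=2$, so that $b=\tau$ and $w(\tau)<0$. Consider the solutions of (\ref{ode}) with $\kappa(0)=k$ and $\kappa'(0)=0$, at fixed $\lambda$. Then $w=\partial\kappa/\partial k$. Their energy is $E=V(k)$, so $\dd E/\dd k=-\kappa''(0)$. Differentiating $\kappa'(\tau)=0$ with respect to $k$ gives
\begin{equation}\label{wtau}
w'(\tau)=\kappa''(0)\,\kappa''(\tau)\,\frac{\partial\tau}{\partial E}.
\end{equation}
The product $\kappa''(0)\kappa''(\tau)$ is negative. Hence $w(\tau)w'(\tau)<0$ if and only if $\partial\tau/\partial E<0$, and (\ref{sturm}) completes the proof.
\end{proof}

It remains to find the sign of $\partial\tau/\partial E$. For small oscillations, this is the sign of
\[
5V'''^2-3V''V''''=(2-18\kappa^2)/\kappa^6
\]
at the minimum of $V$, when that number is not zero \cite{Sc}. Both signs occur as $\lambda$ varies, so some hypothesis is needed. We impose one on the flight time itself.

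\begin{theorem}\label{th-time}
Let $\lambda\in\R$. If $\tau(E,\lambda)\ge\pi/2$, then $\dfrac{\partial\tau}{\partial E}(E,\lambda)<0$.
\end{theorem}

The proof pairs $w$ with a function $F$ such that $\LL F$ changes sign exactly where $w$ does. This device is familiar from uniqueness proofs for ground states \cite{Kw}; the work lies in the choice of $F$. We take the origin of $\theta$ at a minimum of $\kappa$ and write
\[
y=\kappa',\qquad\omega=\frac\pi{2\tau}.
\]
Then $y>0$ on $(0,\tau)$, $y(0)=y(\tau)=0$ and $y'(\tau)<0$.

\begin{lemma}\label{le-rho}
The function $\rho=\sin(2\omega\theta)/y$ is positive on $(0,\tau)$, and $\rho'>0$ there.
\end{lemma}

\begin{proof}
Positivity is clear. We have $\rho'=W/y^2$, where
\[
W=2\omega\cos(2\omega\theta)\,y-\sin(2\omega\theta)\,y' .
\]
The function $W$ vanishes at $0$ and at $\tau$, and $\LL y=0$ gives
\[
W'=\sin(2\omega\theta)\,y\,\Big(1+\frac1{\kappa^2}-4\omega^2\Big).
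\]
The first two factors are positive on $(0,\tau)$. The third is strictly decreasing, and it must change sign because $\int_0^\tau W'\,\dd\theta=0$. Thus $W$ first increases strictly and then decreases strictly, so $W>0$ on $(0,\tau)$.
\end{proof}

\begin{lemma}\label{le-F}
For $c\in\R$, let $A=\cos^2(\omega\theta)-c$ and $F=Ay'-\frac12A'y$. Then
\begin{equation}\label{Fbc}
F'(0)=F'(\tau)=0,\qquad F(\tau)=-c\,y'(\tau),
\end{equation}
and on $(0,\tau)$,
\begin{equation}\label{LF}
\LL F=\frac{2y^2}{\kappa^3}\,(\Theta-c),\qquad\Theta=\cos^2(\omega\theta)+\omega\rho\,\big(\kappa+(1-\omega^2)\kappa^3\big).
\end{equation}
If $\omega\le1$, then $\Theta$ is positive and strictly increasing on $(0,\tau)$.
\end{lemma}

\begin{proof}
We have $F'=Ay''+\frac12A'y'-\frac12A''y$. At both end points $y$, $y''$ and $A'$ vanish, and $A(\tau)=-c$. This proves (\ref{Fbc}).

Differentiating $\LL y=0$ gives $\LL y'=2y^2/\kappa^3$. Therefore
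\[
\LL(Ay')=\frac{2Ay^2}{\kappa^3}+2A'y''+A''y',\qquad\LL(A'y)=2A''y'+A'''y .
\]
The terms containing $A''$ cancel in $\LL F$. Substituting $y''=-(1+\kappa^{-2})y$, we find
\[
\LL F=\frac{2Ay^2}{\kappa^3}-\frac{2A'y}{\kappa^2}-\frac12\,(A'''+4A')\,y .
\]
Now $A'''=-4\omega^2A'$ and $A'=-\omega\sin(2\omega\theta)=-\omega\rho y$, which gives (\ref{LF}).

Suppose that $\omega\le1$. Then $\Theta>0$. Using $\rho\kappa'=\sin(2\omega\theta)$, we compute
\begin{align*}
\Theta'&=-\omega\sin(2\omega\theta)+\omega\sin(2\omega\theta)\big(1+3(1-\omega^2)\kappa^2\big)+\omega\rho'\big(\kappa+(1-\omega^2)\kappa^3\big)\\
&=3\omega(1-\omega^2)\kappa^2\sin(2\omega\theta)+\omega\rho'\big(\kappa+(1-\omega^2)\kappa^3\big).
\end{align*}
The first term is non-negative, and the second is positive by Lemma~\ref{le-rho}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-time}]
The hypothesis means that $\omega\le1$. The solution $w$ of (\ref{w}) has exactly one zero $\theta_*$ in $(0,\tau)$. It is positive before $\theta_*$ and negative after it. In Lemma~\ref{le-F}, choose $c=\Theta(\theta_*)>0$. Then $\LL F$ is negative on $(0,\theta_*)$ and positive on $(\theta_*,\tau)$. Green's formula, together with (\ref{w}) and (\ref{Fbc}), gives
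\[
0>\int_0^\tau w\,\LL F\,\dd\theta=\big[wF'-w'F\big]_0^\tau=c\,w'(\tau)\,y'(\tau).
\]
Since $y'(\tau)<0$, we obtain $w'(\tau)>0$. By (\ref{wtau}), $\partial\tau/\partial E<0$.
\end{proof}

For $\lambda=0$, the monotonicity of $\tau$ is due to Abresch and Langer \cite{AL}. Theorem~\ref{th-time} extends it to $\lambda\ge0$ and also determines the number of ovals. By an \textit{oval} we mean a closed embedded solution of (\ref{EL}) with $\kappa>0$ and $\tau=\pi/2$. The following corollary is not needed in the rest of the paper.

\begin{corollary}
If $\lambda\ge0$, then $\tau$ is a strictly decreasing function of $E$. Up to rotation, there is exactly one oval for each $\lambda\in(-2/\sqrt3,0)$, and there is none for any other $\lambda$.
\end{corollary}

\begin{proof}
Let $\lambda\ge0$. We recall why $\tau>\pi/2$ in this case (compare \cite{Ch,Gu}). Equation (\ref{ode}) and the conservation of $E$ give
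\[
(\kappa^2)''+4\kappa^2=4E+2+6\lambda\kappa+4\ln\kappa .
\]
Hence $f=(\kappa^2)'$ is positive on $(0,\tau)$, vanishes at the end points, and satisfies $f''+4f>0$ in between. Integrating against $\sin(\pi\theta/\tau)$ gives $4>\pi^2/\tau^2$. So there is no oval, and Theorem~\ref{th-time} applies at every energy.

For any $\lambda$, the derivative of $\tau$ is negative wherever $\tau=\pi/2$, so this value is taken at most once. It is taken when $-2/\sqrt3<\lambda<0$, by \cite{Ch}. As $E$ decreases to $\min V$, $\tau$ tends to $\pi/\sqrt{1+r^2}$, where $r>0$ solves $1/r-r=\lambda$. For $\lambda<-2/\sqrt3$ this limit is less than $\pi/2$. At a first energy with $\tau=\pi/2$ we would then have $\partial\tau/\partial E\ge0$, which is impossible. Finally, an oval with $\lambda=-2/\sqrt3$ would persist for slightly smaller $\lambda$, by the implicit function theorem.
\end{proof}

\section{Application to symmetric sets}

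\subsection{Classifying the equilibria}

\begin{theorem}\label{th-stable}
The stable equilibria of the symmetric problem are exactly the centred strips, the centred discs of radius at most $\sqrt3$, and their complements.
\end{theorem}

\begin{proof}
Consider a stable equilibrium. By Proposition~\ref{pr-conn}, $\Sigma=\Gamma\cup(-\Gamma)$.

Suppose first that $\Gamma$ is a line. It cannot pass through the origin, because a half-plane is not symmetric. So $\Sigma$ bounds a centred strip. Conversely, for a strip, condition (\ref{Q}) is the Poincar\'e inequality for the one-dimensional Gaussian measure, and therefore holds.

Suppose next that $\Gamma$ is closed. By Proposition~\ref{pr-closed}, both $\Gamma$ and $-\Gamma$ surround the origin. If they were disjoint they would be nested, which is impossible because they enclose the same area. Hence $\Sigma=\Gamma=-\Gamma$. The function $\kappa$ is then $\pi$-periodic, and the admissible perturbations are the smooth $\pi$-periodic functions of $\theta$.

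If $\Gamma$ is a circle of radius $r$, then $Q[u]$ is a positive multiple of $\int_0^\pi\big(u'^2-(1+r^2)u^2\big)\dd\theta$. By Wirtinger's inequality, the circle is stable if and only if $1+r^2\le4$.

If $\Gamma$ is not a circle, then $\tau=\pi/n$ with $n$ even. Place the origin of $\theta$ at a minimum of $\kappa$. Then $\kappa'$ vanishes at $0$ and at $\pi/2$, and $I=n/2+1$ on $[0,\pi/2]$. If $n\ge4$, then $n_-\ge2$ by Theorem~\ref{th-index}. If $n=2$, then $I=2$ and $\tau=\pi/2$, so $n_-=2$ by Theorems~\ref{th-index} and~\ref{th-time}.

In both cases, extend the first two Neumann eigenfunctions by even reflection at $0$ and $\pi/2$. Since $\kappa$ is even about these points, the extensions are smooth and $\pi$-periodic. By (\ref{Qtheta}), $Q$ is negative definite on their span. This contradicts stability.
\end{proof}

\subsection{Comparing the perimeters}

Only explicit candidates remain. The exterior of the centred disc of radius $r$ has measure $q=e^{-r^2/2}$ and perimeter
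\[
D(q)=re^{-r^2/2}=q\sqrt{2\ln(1/q)} .
\]

\begin{lemma}\label{le-comp}
\textup{(i)} If $0<q<1/2$, then $D(q)<D(1-q)$.

\textup{(ii)} On $[0,\infty)$, the function $h$ is strictly increasing, and $G$ decreases strictly from $2/\pi$ to $-\infty$.
\end{lemma}

\begin{proof}
(i) The function $m(q)=q\ln(1/q)/(1-q)$ has derivative $\big(\ln(1/q)-1+q\big)/(1-q)^2$, which is positive on $(0,1)$. Moreover, $D(q)^2/D(1-q)^2=m(q)/m(1-q)$.

(ii) Let $Z$ be a standard normal variable. Conditionally on $Z>a$, its mean is $h(a)$ and its variance is $1+ah-h^2$. Hence $h'=h(h-a)$ lies in $(0,1)$, and $G'=2h(h'-1)<0$. Clearly $G(0)=2/\pi$. The expansion $\Psi=\phi\,\big(a^{-1}-a^{-3}+O(a^{-5})\big)$ gives $G=-2\ln a+O(1)$ as $a\to\infty$.
\end{proof}

Let $a_*$ be the unique zero of $G$, and set $q_*=2\Psi(a_*)$. Numerically, $a_*\simeq1.050$ and $q_*\simeq0.294$.

\begin{theorem}\label{th-sym}
Let $0<q\le1/2$, and define $a$ and $r$ by $2\Psi(a)=e^{-r^2/2}=q$. Every measurable set $\Omega=-\Omega\subset\R^2$ with $\gamma(\Omega)=q$ satisfies
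\[
P(\Omega)\ge\min\{2\phi(a),\,D(q)\}.
\]
Up to rotation, and up to complementation when $q=1/2$, equality holds exactly for
\begin{itemize}
\item the set $\{|x_1|>a\}$, if $q<q_*$;
\item the set $\{|x|>r\}$, if $q>q_*$;
\item both of these sets, if $q=q_*$.
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition~\ref{pr-reg} and Theorem~\ref{th-stable}, a minimiser exists and is a centred disc, a centred strip, or the complement of one.

The disc of measure $q$ has perimeter $D(1-q)$. For $q<1/2$, this exceeds the perimeter $D(q)$ of $\{|x|>r\}$, by Lemma~\ref{le-comp}(i). The strip of measure $q$ has half-width $\tilde a$ with $2\Psi(\tilde a)=1-q$. For $q<1/2$ we have $0<\tilde a<a$, so its perimeter $2\phi(\tilde a)$ exceeds the perimeter $2\phi(a)$ of $\{|x_1|>a\}$.

It remains to compare the two exterior sets. Since $2\phi(a)=q\,h(a)$,
\[
\big(2\phi(a)\big)^2-D(q)^2=q^2G(a).
\]
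By Lemma~\ref{le-comp}(ii), this is negative for $q<q_*$, zero for $q=q_*$ and positive for $q>q_*$.
\end{proof}

In particular, a symmetric planar set of measure $1/2$ has Gaussian perimeter at least $\sqrt{(\ln2)/2}$. Equality holds only for the centred disc and its complement.

\section{Application to sectors}

\subsection{Classifying the equilibria}

\begin{proposition}\label{pr-sec}
The boundary of a stable equilibrium of the sector problem is one of the following:
\begin{itemize}
\item[(a)] a centred circular arc of radius $r$, with $1+r^2\le\pi^2/\alpha^2$;
\item[(b)] a ray orthogonal to one side, which requires $\alpha\ge\pi/2$;
\item[(c)] a non-circular arc joining the two sides, with strictly monotone curvature and $\tau=\alpha$, which requires $\alpha<\pi/2$.
\end{itemize}
\end{proposition}

\begin{proof}
The boundary $\Sigma$ is connected, by Proposition~\ref{pr-conn}. It is not a closed curve, since by Proposition~\ref{pr-closed} it would surround the origin.

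Suppose that $\Sigma$ is straight. The sector contains no full line, and no segment is orthogonal to the sides at both of its ends. So $\Sigma$ is a ray orthogonal to one side. Such a ray stays in the sector if and only if $\alpha\ge\pi/2$.

If $\Sigma$ is a centred circular arc, then $Q[u]$ is a positive multiple of $\int_0^\alpha\big(u'^2-(1+r^2)u^2\big)\dd\theta$, with no boundary condition on $u$. Stability is then equivalent to the inequality in (a).

In the remaining case, $\Sigma$ is a compact arc with non-constant curvature. The sides pass through the origin, so orthogonality means that $\langle x,T\rangle=0$ at both ends. By (\ref{geom}), $\kappa'=0$ there. Stability requires $n_-\le1$. Theorems~\ref{th-index} and~\ref{th-time} then give $I=2$ and $\tau<\pi/2$.

After a rotation, and a reflection if necessary, $\kappa$ increases on $[0,\tau]$. The end points are $p(0)N(0)$ and $p(\tau)N(\tau)$. Both $p$ and $|x|$ increase with $\kappa$, so $p(\tau)>p(0)$ and $|p(\tau)|>|p(0)|$. It follows that $p(\tau)>0$. The first coordinate of $x$ has derivative $-\sin\theta/\kappa<0$ on $(0,\tau)$, whence
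\[
p(0)>p(\tau)\cos\tau>0 .
\]
The end points therefore subtend the angle $\tau$ at the origin. They lie on the sides of the sector, so $\alpha=\tau<\pi/2$.
\end{proof}

The arcs in (c) are the pieces of the rounded polygons of \cite{AC}.

\subsection{Comparing the perimeters}

Define $a_0$ by $h(a_0)=\sqrt{2\ln2}$, and set $\alpha_0=2\pi\Psi(a_0)$. Numerically, $\alpha_0\simeq0.583\,\pi$.

\begin{theorem}\label{th-sec}
Let $0<q\le1/2$.

\textup{(i)} Suppose that $\pi/2\le\alpha<\pi$, and define $a>0$ and $r$ by $\Psi(a)=q\alpha/\pi$ and $e^{-r^2/2}=q$. The least perimeter in the sector problem is
\[
\min\Big\{\frac{\phi(a)}2,\ \frac\alpha{2\pi}D(q)\Big\}.
\]
Up to reflection in the bisector, and up to complementation when $q=1/2$, the minimisers are exactly
\begin{itemize}
\item the set $\{x_1>a,\ x_2>0\}$, if $G(a)<2\ln(2\alpha/\pi)$;
\item the set $U\cap\{|x|>r\}$, if $G(a)>2\ln(2\alpha/\pi)$;
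\item both of these sets, in the case of equality.
\end{itemize}
The second set is minimising for some $q$ if and only if $\alpha\le\alpha_0$.

\textup{(ii)} Suppose that $0<\alpha<\pi/2$ and $2\ln(1/q)>\pi^2/\alpha^2-1$. Then every minimiser is bounded by a non-circular arc of type \textup{(c)}.
\end{theorem}

\begin{proof}
The set $U\cap\{|x|>r\}$ has the prescribed measure and has perimeter $\alpha D(q)/(2\pi)$. For $q<1/2$, Lemma~\ref{le-comp}(i) shows that this is less than the perimeter of the centred circular sector of the same measure.

(i) By Propositions~\ref{pr-reg} and~\ref{pr-sec}, a minimiser is bounded by a centred arc or by a ray. A ray at distance $t>0$ from the vertex has weighted length $\phi(t)/2$ and cuts off a quadrant of measure $\Psi(t)/2$. If the quadrant has the prescribed measure, then $t=a$. If its complement has the prescribed measure and $q<1/2$, then $t<a$ and the perimeter is larger.

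To compare the two remaining candidates, write $\phi(a)/2=\alpha q\,h(a)/(2\pi)$ and note that
\[
h(a)^2-2\ln(1/q)=G(a)-2\ln(2\alpha/\pi).
\]
This gives the stated alternatives. By Lemma~\ref{le-comp}(ii), the right-hand side increases with $q$. The circular arc is therefore minimising for some $q$ if and only if it is minimising for $q=1/2$. In that case $\Psi(a)=\alpha/(2\pi)$, and the condition reads $h(a)^2\ge2\ln2$. It is equivalent to $a\ge a_0$, that is, to $\alpha\le\alpha_0$.

(ii) The hypothesis implies $q<1/2$. A minimiser bounded by a centred arc would thus be $U\cap\{|x|>r\}$ with $r^2=2\ln(1/q)$. This violates the inequality in Proposition~\ref{pr-sec}(a). Case (b) is not available when $\alpha<\pi/2$, so only case (c) remains.
\end{proof}

\section{Conclusion}

We have solved the symmetric Gaussian isoperimetric problem in the plane for every value of the measure, and we have classified its stable equilibria. For convex sectors, the opening $\pi/2$ is the exact threshold from which circular arcs and rays suffice for all measures. Both results rest on the count of axis crossings in Theorem~\ref{th-index} and on the sign of the derivative of the flight time in Theorem~\ref{th-time}. No proof depends on the numerical values quoted for $a_*$, $q_*$ and $\alpha_0$.

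Two questions are not settled here. For $\alpha<\pi/2$, we have not determined the full range of measures for which non-circular arcs are optimal. For $d\ge3$, the symmetric problem remains open, and our argument does not apply directly because the boundary is no longer described by an ordinary differential equation.

\appendix

\section{Existence and regularity of minimisers}\label{app}

We prove Proposition~\ref{pr-reg}. The arguments are standard away from the origin, which has to be examined separately.

\paragraph{Existence.} A minimising sequence has locally bounded Euclidean perimeter in $U$. A subsequence converges in $L^1_{\rm loc}(U)$, and hence in $L^1(U,\gamma)$ because $\gamma$ is finite. The measure and the symmetry pass to the limit, and $P$ is lower semicontinuous \cite{Ma}. The limit $\Omega$ is therefore a minimiser.

\paragraph{Regularity away from the origin.} Let $\Omega$ be any minimiser. A small change $\delta$ in its measure can be corrected at a cost $O(|\delta|)$ in perimeter, by a smooth deformation supported near a point of the reduced boundary \cite[Section~17.5]{Ma}. In the symmetric problem, every modification in a small ball away from the origin is repeated in the antipodal ball. It follows that $\Omega$ is an almost minimiser of perimeter near each point of $U\setminus\{0\}$. Near a point on a side of the sector, other than the vertex, the same is true of the set obtained by reflecting $\Omega$ in that side. Indeed, $g$ is invariant under the reflection, and each half of a competitor is a competitor for $\Omega$.

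By the regularity theory for such sets \cite{Ma,Mo}, and since the dimension is two, the relative boundary $\Sigma$ is a smooth embedded curve away from the origin. It is orthogonal to the sides at its end points, by the reflection symmetry. The first variation gives (\ref{EL}), with the same $\lambda$ on all components. The second variation gives (\ref{Q}) for the admissible perturbations of zero mean supported away from the origin \cite{RCBM,CaR}. There is no boundary term because the sides are straight. It remains to prove that the origin is not in the closure of $\Sigma$.

\paragraph{The origin.} Suppose the contrary, and denote by $B_t$ the centred disc of radius $t$. In $B_1$, the curve $\Sigma$ has finite length, and $|\kappa|\le1+|\lambda|$. A component of $\Sigma\setminus\{0\}$ contained in $B_1$ is either a closed curve or an arc whose ends lie at the origin or orthogonally on a side. Its total absolute curvature is therefore bounded below by a positive constant, depending only on $\alpha$ in the sector problem, and so its length is bounded below as well. Any other component that meets $B_{1/2}$ has length at least $1/2$ in $B_1$. Hence only finitely many components meet $B_{1/2}$.

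Near the origin, $\Sigma$ thus consists of finitely many arcs issuing from the origin, each with a limiting tangent. For small $\epsilon$, they divide $U\cap B_\epsilon$ into curvilinear wedges that belong alternately to $\Omega$ and to its complement.

In the symmetric problem, let $2j$ be the number of wedges. The antipodal map shifts them cyclically by $j$ places and preserves $\Omega$, so $j$ is even. There are then at least four wedges, and one of them has opening $\beta\le\pi/2$ at the origin. Exchange $\Omega$ with its complement in this wedge and in the antipodal one. In each of them we remove boundary of length $(2+o(1))\epsilon$ and add a circular arc of length $(\beta+o(1))\epsilon$.

In the sector problem, the openings of the two wedges adjacent to the sides have sum at most $\alpha<\pi$. One of them, say the one adjacent to the positive $x_1$-axis, has opening $\beta<\pi/2$. The arc bounding it is a graph over this axis near the origin. Exchange $\Omega$ with its complement in the region below this graph for $0<x_1<\epsilon$. We remove boundary of length $(1/\cos\beta+o(1))\epsilon$ and add a segment of length $(\tan\beta+o(1))\epsilon$.

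In both cases the perimeter decreases by at least a fixed positive multiple of $\epsilon$, since $g$ is continuous and positive at the origin. The measure changes by $O(\epsilon^2)$ and can be restored away from the origin at a cost $O(\epsilon^2)$. This contradicts the minimality of $\Omega$ and completes the proof.\qed

\end{document}
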